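# Correlation length and near-critical two-point function for 4-dimensional weakly self-avoiding walk and $|\varphi|^4$ spins

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the weakly coupled $n$-component $|\varphi|^4$ model on $\mathbb Z^4$, and for the continuous-time weakly self-avoiding walk ($n=0$), we prove an asymptotic formula for the near-critical two-point function which holds uniformly from the critical regime to the Ornstein–Zernike regime. It follows that the true correlation length is asymptotic to an explicit multiple of $\varepsilon^{-1/2}(\log\varepsilon^{-1})^{\frac12\frac{n+2}{n+8}}$ for every $n\ge0$. The correlation lengths of all orders $p>0$ are obtained at one and the same coupling constant. The proof stops the renormalisation group just beyond the mass scale and performs the remaining integral by a cluster expansion.

## 1 Introduction and main results

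### 1.1 Introduction

In four dimensions, mean-field scaling is modified by logarithms, as predicted in [7, 19, 25]. For the weakly coupled $|\varphi|^4$ model and the weakly self-avoiding walk, the renormalisation group method of Bauerschmidt, Brydges and Slade has given the divergence of the susceptibility [2, 4] and the decay of the critical two-point function [3, 23].

Bauerschmidt, Slade, Tomberg and Wallace [6] extended the method to the correlation length $\xi_p$ of order $p$. Their estimates beyond the mass scale have any prescribed power-law decay, provided the coupling $g$ is small depending on that power. They left open both the true correlation length $\xi$ and the treatment of all $p$ at a fixed $g$.

For $n=1$, Hara and Tasaki [15] determined $\xi$ up to multiplicative constants. For the Ising and one-component $\varphi^4$ models without a weak-coupling assumption, Duminil-Copin and Panis [13] obtained the exponent $\frac12$ but not the power of the logarithm; see also [22]. Ornstein–Zernike decay at a fixed subcritical point is proved for related models in [12, 17, 21], without uniformity near criticality. A uniform description of the crossover to critical decay was recently found by Liu and Slade [20], for self-avoiding walk in dimensions $d\ge5$ and percolation in dimensions $d\ge15$. It relies on the lace expansion, which is not available for $d=4$.

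We prove such a description in dimension four, for all $n\ge0$, and deduce the answers to both questions left open in [6].

### 1.2 Definitions of the models

Let $\Lambda=\mathbb Z^4/L^N\mathbb Z^4$, let $\Delta$ be the lattice Laplacian, and let $|\cdot|$ be the Euclidean norm. Fix $g>0$ and $\nu\in\mathbb R$.

For $n\ge1$, the $|\varphi|^4$ model is the probability measure on $(\mathbb R^n)^\Lambda$ with density proportional to
$$\exp\Big[-\sum_{y\in\Lambda}\Big(\tfrac g4|\varphi_y|^4+\tfrac\nu2|\varphi_y|^2+\tfrac12\varphi_y\cdot(-\Delta\varphi)_y\Big)\Big].$$
Its two-point function is $G_{x,N}=n^{-1}\langle\varphi_0\cdot\varphi_x\rangle$.

For $n=0$, let $X$ be the continuous-time walk on $\Lambda$ with generator $\Delta$, started at $0$, with expectation $\mathsf E$. Let $I(T)=\int_0^T\int_0^T1_{X(s)=X(t)}\,ds\,dt$, and set
$$G_{x,N}=\int_0^\infty\mathsf E\big(e^{-gI(T)}1_{X(T)=x}\big)e^{-\nu T}dT .$$

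In both cases, let $G_x=\lim_NG_{x,N}$ and $\chi=\lim_N\sum_xG_{x,N}$. For $n=0$, $G_x$ is given by the same formula with the walk on $\mathbb Z^4$.

The following facts are proved in [2, 4, 23] for $L$ large and $g$ small. There is a critical value $\nu_c$ such that the limits exist for $\nu=\nu_c+\varepsilon$ with small $\varepsilon>0$. There are also a renormalised mass $m=m(\varepsilon)$, a field strength $z_0=z_0(\varepsilon)=O(g)$, and a constant $\tilde A_{g,n}>0$, such that
$$\chi=\frac{1+z_0}{m^2},\qquad m^2\sim\tilde A_{g,n}^{-1}\,\varepsilon\,(\log\varepsilon^{-1})^{-\frac{n+2}{n+8}}\quad(\varepsilon\downarrow0).\tag{1.1}$$

The correlation length in the direction of $x\in\mathbb Z^4\setminus\{0\}$, and the correlation length of order $p>0$, are
$$\xi=\lim_{l\to\infty}\frac{l|x|}{-\log G_{lx}},\qquad \xi_p=\Big(\chi^{-1}\sum_y|y|^pG_y\Big)^{1/p}.$$

### 1.3 Main results

The Green function of $-\Delta_{\mathbb R^4}+1$ is $\mathcal G(|y|)$, where $\mathcal G(s)=\mathrm K_1(s)/(4\pi^2s)$ and $\mathrm K_1$ is the modified Bessel function. The function $\mathcal G$ is decreasing, with $\mathcal G(s)\asymp s^{-2}$ for $s\le1$ and $\mathcal G(s)\asymp s^{-3/2}e^{-s}$ for $s\ge1$. We define
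$${\sf c}_p^p=\int_{\mathbb R^4}|y|^p\mathcal G(|y|)\,dy=2^p\,\Gamma(1+\tfrac p2)\Gamma(2+\tfrac p2)\ge1,\qquad \gamma=\frac1{\log m^{-1}}\asymp\frac1{\log\varepsilon^{-1}} .$$
Constants may depend on $n,L,g$, but never on $\varepsilon,x,p,N$.

**Theorem 1.1.** *Let $n\ge0$. Let $L$ be sufficiently large and $g>0$ sufficiently small, depending on $n$. For each sufficiently small $\varepsilon>0$ there is a norm $|\cdot|_\varepsilon$ on $\mathbb R^4$, with $|x|_\varepsilon=|x|(1+O(\gamma))$, such that for all $x\in\mathbb Z^4\setminus\{0\}$,*
$$G_x(g,\nu_c+\varepsilon)=(1+z_0)\,m^2\,\mathcal G(m|x|_\varepsilon)\Big[1+O\Big(\frac1{\log(1+|x|)}+\gamma\Big)\Big].\tag{1.2}$$

The error in (1.2) is a relative error, and there is no upper restriction on $m|x|$.

**Theorem 1.2.** *Under the same hypotheses, the limit defining $\xi$ exists. Uniformly in the direction and in $p>0$,*
$$\xi=m^{-1}(1+O(\gamma)),\qquad \xi_p={\sf c}_p\,m^{-1}\exp\big[O\big((1+p^{-1})\gamma\big)\big].$$
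*In particular, as $\varepsilon\downarrow0$,*
$$\xi\sim\tilde A_{g,n}^{1/2}\,\varepsilon^{-1/2}(\log\varepsilon^{-1})^{\frac12\frac{n+2}{n+8}},\qquad \xi_p\sim{\sf c}_p\,\xi\quad\text{for every }p>0.$$

Exponential control also gives information about walks of fixed length. Let $\mathsf E_T$ denote expectation for the walk on $\mathbb Z^4$ under the probability measure with weight $e^{-gI(T)}$. For small $v\in\mathbb R^4$, let $b(v)=\tilde A_{g,0}|v|^2(\log|v|^{-2})^{1/4}$.

**Corollary 1.3.** *Let $n=0$ and let $g>0$ be small. As $v\to0$, uniformly in $T\ge1/b(v)$,*
$$\log\mathsf E_T\,e^{v\cdot X(T)}=(1+o(1))\,T\,b(v)+O(\log\log T).$$
*Consequently $\mathsf E_T|X(T)|^2=O\big(T(\log T)^{1/4}\log\log T\big)$ as $T\to\infty$.*

The conjectured order of the mean-square displacement is $T(\log T)^{1/4}$. This is known for a hierarchical model [8], and we do not prove it here. We also do not remove the restriction to small $g$ or, for $n\ge1$, to tori of side $L^N$.

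### 1.4 The method

We use the renormalisation group only in its published form, up to a bounded number of scales beyond the mass scale. Its output is controlled through finitely many derivatives in the boson field, whereas a cluster expansion for the remaining integral requires derivatives of all orders.

To overcome this, we write the remaining covariance as $\Gamma+PDP$. Here $\Gamma$ and $P$ have finite range, $D$ is small, and $P\delta_u$ has controlled Cameron–Martin norm with respect to $\Gamma$. Integration with covariance $\Gamma$ makes the activities entire in exactly the directions in which $D$ differentiates them.

The expansion in $D$ then converges by local factorial bounds, in the tradition of Glimm, Jaffe and Spencer [14]. Spencer's decoupling argument [24], applied to lattice spin systems in [21], shows that the one-particle irreducible kernel decays faster than $G$. The final Fourier analysis uses the optimal exponential tilt, as in [20].

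## 2 Proof of main results

We identify translation-invariant operators with their kernels, so that products are convolutions, and write $\hat f(k)=\sum_yf_ye^{-ik\cdot y}$. Let
$$M=-\Delta+m^2,\qquad C=M^{-1},\qquad\tilde G=G/(1+z_0).$$
Two known estimates cover distances of order at most $m^{-1}$. For $x\neq0$,
$$|\tilde G_x-C_x|\lesssim\Big(\frac1{\log(1+|x|)}+\gamma\Big)|x|^{-2},\qquad C_x=m^2\mathcal G(m|x|)+O(|x|^{-3}).\tag{2.1}$$
The first is from [23] and is recalled at the start of [6, Section 2]. The second is standard, and follows for example by integration of [1, (1.37)].

Larger distances are covered by the next two propositions. The first is the main step and is proved in Sections 3–5. The second is proved in Appendix A.

**Proposition 2.1.** *There is a constant $R_1$ such that, for small $\varepsilon$, there are real even functions $A,S$ on $\mathbb Z^4$ with the following properties. For every multi-index $\alpha$,*
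$$\sum_ye^{\frac32m|y|}\big(|\nabla^\alpha A_y|+m^{-2}|\nabla^\alpha S_y|\big)\le c_\alpha\gamma\,m^{|\alpha|}.\tag{2.2}$$
*Moreover, $|\tilde G_x-\mathsf U_x|\lesssim\gamma m^2e^{-\frac32m|x|}$ whenever $m|x|\ge R_1$, where*
$$\mathsf U_x=\int_{[-\pi,\pi]^4}\frac{1+\hat A(k)}{\hat M(k)-\hat S(k)}e^{ik\cdot x}\frac{dk}{(2\pi)^4}.$$

**Proposition 2.2.** *If real even functions $A,S$ obey (2.2) and $m$ is small, then there is a norm with $|x|_\varepsilon=|x|(1+O(\gamma))$ such that $\mathsf U_x=m^2\mathcal G(m|x|_\varepsilon)(1+O(\gamma))$ for $m|x|\ge1$.*

*Proof of Theorem 1.1.* We may take $R_1\ge1$. For $m|x|\ge R_1$, combine the two propositions with $e^{-\frac32m|x|}\lesssim\mathcal G(m|x|_\varepsilon)$. For $m|x|\le R_1$, use (2.1), together with $m^2\mathcal G(m|x|)\asymp|x|^{-2}$ and $\mathcal G(m|x|_\varepsilon)=\mathcal G(m|x|)(1+O(\gamma))$. ∎

*Proof of Theorem 1.2.* By (1.2), $\xi^{-1}=m|x|_\varepsilon/|x|$.

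By (1.1), $\xi_p^p=m^2\sum_x|x|^p\tilde G_x$. The terms with $|x|\le m^{-1/2}$ contribute $O(m^{1-p/2})$, which is $O(m)\,{\sf c}_p^pm^{-p}$. For the other terms the relative error in (1.2) is $O(\gamma)$. Also, for $y$ in the unit cube centred at $x$, we have $|x|^p=|y|^pe^{O(p\gamma)}$ and $|x|_\varepsilon=|y|e^{O(\gamma)}$.

Since $\mathcal G$ is decreasing, these terms are bounded above and below by $e^{O((1+p)\gamma)}$ times
$$m^4\int_{\mathbb R^4}|y|^p\,\mathcal G(e^{\mp c\gamma}m|y|)\,dy={\sf c}_p^pm^{-p}e^{\pm c\gamma(p+4)}.$$
Here the region $|y|\le2m^{-1/2}$ carries only a fraction $O(m)$ of the integral. Taking $p$th roots and using (1.1) completes the proof. ∎

*Proof of Corollary 1.3.* The function $c_T(v)=\mathsf E\,e^{-gI(T)+v\cdot X(T)}$ is locally bounded and submultiplicative in $T$. Its Laplace transform is $\chi_v(\nu)=\sum_xG_xe^{v\cdot x}$. Fix $\delta\in(0,1)$ and set $\nu_\pm=\nu_c+(1\pm\delta)b(v)$. The corresponding masses obey $m^2\sim(1\pm\delta)|v|^2$. Theorem 1.1 therefore gives, for small $v$,
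$$\chi_v(\nu_-)=\infty,\qquad\chi_v(\nu_+)\le c_\delta|v|^{-2}.$$
By submultiplicativity, the first statement forces $c_T(v)\ge e^{\nu_-T}$ for all $T$.

For the upper bound we use an averaging argument, in the spirit of [16]. By Markov's inequality there is $s\in(0,T)$ such that $c_t(v)e^{-\nu_+t}\le3\chi_v(\nu_+)/T$ for both $t=s$ and $t=T-s$. Hence, for $T\ge1/b(v)$,
$$c_T(v)\le c'_\delta\,e^{\nu_+T}(\log T)^{1/2}.$$
The same arguments with $v=0$, using $\nu_c$ and $\nu_c+1/T$, give $1\le c_T(0)e^{-\nu_cT}\lesssim(\log T)^{1/2}$. Since $\delta$ is arbitrary, the first claim follows.

For the second claim, choose $v$ along a coordinate axis with $Tb(v)=\log\log T$. Then $\mathsf E_Te^{\pm v\cdot X(T)}\le(\log T)^{c}$. It follows that $\mathsf E_T|X(T)|^2\lesssim|v|^{-2}(\log\log T)^2\asymp T(\log T)^{1/4}\log\log T$. ∎

## 3 Renormalisation group method

This section states the results we take from the literature. They are those summarised in [6, Section 3], with the original norm parameters ($s=0$ there). In particular, the smallness required of $g$ does not involve $p$.

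### 3.1 Gaussian integral representation

For $n\ge1$, let $\tau_y=\frac12|\varphi_y|^2$ and $\tau_{\Delta,y}=\frac12\varphi_y\cdot(-\Delta\varphi)_y$, and let $h_0=h_x=n^{-1/2}(1,\dots,1)$.

For $n=0$, the boson field $\varphi$ has two real components and there are also fermion fields $\psi,\bar\psi$. We add $\psi_y\bar\psi_y$ to $\tau_y$, and $-\frac12(\psi_y\Delta\bar\psi_y+(\Delta\psi_y)\bar\psi_y)$ to $\tau_{\Delta,y}$. We take $h_0=(1,-i)/\sqrt2$ and $h_x=(1,i)/\sqrt2$. In all cases $h_0\cdot h_x=1$.

For a positive semidefinite covariance $w$, let $\mathbb E_w\theta$ denote Gaussian convolution in all fields. On polynomials it equals $e^{\mathcal L_w}$, where $\mathcal L_w$ is the Laplacian associated with $w$. Let $g_0=g(1+z_0)^2$ and $\nu_0=(1+z_0)\nu-m^2$, and define
$$Z_0=e^{-\sum_y(g_0\tau_y^2+\nu_0\tau_y+z_0\tau_{\Delta,y})}\,O_0O_x,\qquad O_y=1+\sigma_y\,h_y\cdot\varphi_y .$$
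We work modulo $\sigma_0^2$ and $\sigma_x^2$. Under $\mathbb E_C$, weighted by the exponential factor in $Z_0$ and normalised, the boson field has mean zero and covariance $\delta_{ii'}\tilde G_{u-v,N}$ [3, 23].

### 3.2 Covariance decomposition

On $\mathbb Z^4$ we have $C=\sum_{i\ge1}C_i$. The $C_i$ are even and positive semidefinite, and $C_{i;y}=0$ for $|y|\ge\frac12L^i$. For all $\alpha$,
$$|\nabla^\alpha C_{i;y}|\le c_\alpha(1+m^2L^{2(i-1)})^{-2}L^{-(i-1)(2+|\alpha|)}.\tag{3.1}$$
See [1, 5], or [6, Proposition 4.2]. Kernels on $\Lambda$ are obtained by periodisation, which preserves Fourier multipliers.

Given an integer $j_0\ge1$, to be fixed below, we set
$$j=\lfloor\log_Lm^{-1}\rfloor+j_0,\qquad r=L^j,\qquad\mu=mr\in(L^{j_0-1},L^{j_0}],$$
$$w=\sum_{i\le j}C_i,\qquad C_>=C-w.$$
Summation of (3.1) gives, on $\mathbb Z^4$ and on $\Lambda$, with constants independent of $j_0$,
$$\|\nabla^\alpha C_>\|_\infty+r^{-4}\|\nabla^\alpha C_>\|_1\le c_\alpha\,\mu^{-4}r^{-2-|\alpha|}.\tag{3.2}$$

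### 3.3 Norms

Pave $\Lambda$ by blocks $B$ of side $r$. A polymer $X$ is a union of blocks, and $|X|$ is the number of its blocks. Blocks which touch, even at a corner, are adjacent. The neighbourhood $X^\square$ is the union of all connected polymers with at most 16 blocks that intersect $X$.

Let $\ell=\ell_0/r$, where $\ell_0$ and $p_\Phi\ge4$ are the constants fixed in [10]. Let $\|\varphi\|_B$ be the infimum of $\ell^{-1}\max_{y,\,|\alpha|\le p_\Phi}r^{|\alpha|}|\nabla^\alpha\varphi'_y|$ over fields $\varphi'$ equal to $\varphi$ on $B^\square$. The fluctuation-field regulator is
$$\mathcal R(X,\varphi)=\exp\sum_{B\subset X}\|\varphi\|_B^2 .$$

We need only the part of the $T_\varphi$ seminorm of [9] which involves no boson derivatives. For $n\ge1$ this is $|F|_\varphi=|F(\varphi)|$. For $n=0$, write $F=\sum_{\mathbf y}\frac1{\mathbf y!}F_{\mathbf y}(\varphi)\psi^{\mathbf y}$, summed over sequences of fermion labels of any length, and set
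$$|F|_\varphi=\sup_f\Big|\sum_{\mathbf y}\frac1{\mathbf y!}F_{\mathbf y}(\varphi)f_{\mathbf y}\Big|.$$
The supremum is over arrays such that $|\nabla^\alpha f_{\mathbf y}|\le\ell^{|\mathbf y|}r^{-|\alpha|}$ whenever $\alpha$ has at most $p_\Phi$ differences in each argument. (The smoothness cutoff $p_{\mathcal N}$ of [9] restricts only boson arguments.)

For $F=F^\varnothing+\sigma_0F^0+\sigma_xF^x+\sigma_0\sigma_xF^{0x}$ and $\mathfrak s>0$, let
$$|F|_{\varphi,\mathfrak s}=|F^\varnothing|_\varphi+\mathfrak s\,(|F^0|_\varphi+|F^x|_\varphi)+\mathfrak s^2|F^{0x}|_\varphi .$$
This seminorm is submultiplicative [9, Proposition 3.7]. We regard $\sigma_y$ as a field located at $y$.

### 3.4 The effective interaction

**Theorem 3.1** ([2, 3, 4, 10, 11, 23]). *Let $L$ be large, $g$ and $\varepsilon$ small, $|x|\ge Lr$, and $N$ large. There is a constant $\mathcal N>0$, independent of the fields, such that*
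$$\mathbb E_w\theta Z_0=\mathcal N\sum_YK(Y)\prod_{B\subset\Lambda\setminus Y}I(B),$$
*where the sum is over polymers and*
$$I(B)=e^{-V(B)}(1+W(B))\prod_{y\in\{0,x\}\cap B}(1+\lambda_y\sigma_yh_y\cdot\varphi_y).$$
*All factors are even in the fermion fields. The following hold with constants independent of $m,x,N$.*

1. *$V(B)=\sum_{y\in B}(g_j\tau_y^2+\nu_j\tau_y+z_j\tau_{\Delta,y})$, with $g_j>0$ and $g_j+r^2|\nu_j|+|z_j|+|\lambda_y-1|\lesssim\gamma$.*
2. *$W(B)$ depends only on fields in $B^\square$, and $|W(B)|_{\varphi,1/\ell}\lesssim\gamma(1+\|\varphi\|_B)^6$.*
3. *$K(\varnothing)=1$, $K$ factorises over connected components, and $K(Y)$ depends only on fields in $Y^\square$. There is $a_0>0$ such that, for connected $Y$,*
$$|K(Y)|_{\varphi,1/\ell}\le c\gamma\,(c\gamma)^{a_0(|Y|-16)_+}\,\mathcal R(Y,\varphi).$$

We indicate how this weakened form is read off from the references. Since $j$ exceeds the mass scale, the running coupling obeys $\tilde g_j\lesssim\gamma$. Since $j$ is below the coalescence scale $j_x=\lfloor\log_L(2|x|)\rfloor$, neither $\mathcal N$ nor $W$ has a $\sigma_0\sigma_x$ term.

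With $\mathfrak s=\tilde g_j/\ell$, the polynomial $W$ has degree at most 6 and $T_0$ seminorm $O(\tilde g_j^2)$ [10, Section 4]. With the same $\mathfrak s$, the norm of [11, Section 1.7] gives item 3 with prefactor $O(\tilde g_j^3)$. Raising $\mathfrak s$ to $1/\ell$ costs $\tilde g_j^{-1}$ for $W$ and $\tilde g_j^{-2}$ for $K$.

Finally, $\lambda_y=1+O(\gamma)$ at scale $j_x$ [6, Section 3.6]. The same holds at scale $j$, because the increments of $\lambda_y$ beyond the mass scale are $O(\gamma)$ times a geometrically decaying sequence.

## 4 Integration beyond the mass scale

The parameters are chosen in the following order: $j_0$ large, a cutoff $R$ large, an activity bound $\epsilon$ small, then $m$ small, and finally $N$ large.

### 4.1 Splitting the remaining covariance

Define
$$P=MC_>=1-Mw .$$
Since $w$ and $C_>$ are positive semidefinite, $0\le\hat P\le1$. Both $P$ and $MP$ have range at most $r$. By (3.2), $\|P\|_\infty\lesssim r^{-4}$ and $\|MP\|_\infty\lesssim r^{-6}$.

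For $m|y|\ge1$ we have the standard estimate
$$|\nabla^\alpha C_y|\le c_\alpha m^{2+|\alpha|}e^{-0.95m|y|}.$$
To see this, shift the Fourier contour by $i\kappa$ with $\kappa=0.95\,m\,y/|y|$. Then $\operatorname{Re}\hat M(k+i\kappa)\gtrsim m^2+|k|^2$, and $|\alpha|+3$ integrations by parts give the bound.

Let $\vartheta$ be a smooth radial function which equals 1 on the unit ball and vanishes outside the ball of radius 2. For $R\ge2$, set
$$D_y=C_y\big(1-\vartheta(y/Rr)\big),\qquad Q=MD .$$
With constants independent of $R$,
$$|\nabla^\alpha D_y|\le c_\alpha e^{-R/20}m^{2+|\alpha|}e^{-0.9m|y|}.\tag{4.1}$$
The same bound holds on $\Lambda$ with the torus distance. Since $MC$ vanishes away from the origin, $Q$ has range at most $2Rr+1$. We take $R$ large enough that $\|Q\|_1\le\frac14$.

Now define
$$\Gamma=C_>-PDP,\qquad E=w+\Gamma=C-PDP .$$
The identities $\Gamma=P(C-D+wQ)$ and $\hat\Gamma=\hat C_>(1-\hat P\hat Q)$ show that
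$$\Gamma\text{ and }E\text{ have range at most }(2R+2)r,\qquad\tfrac34C_>\le\Gamma\le\tfrac54C_> .\tag{4.2}$$
We also have $|\hat P^2\hat D|\le\frac14\hat C\le\hat E$. The kernel $D$ need not be positive semidefinite.

On the range of $\Gamma$, which is also the range of $P$, let $|f|_\Gamma^2=(\bar f,\Gamma^{-1}f)$. Since $\hat P^2\le\frac43\hat M\hat P\,\hat\Gamma$, the bound on $MP$ gives
$$|P\eta|_\Gamma^2\le\omega^2\sum_B\Big(\sum_{u\in B}|\eta_u|\Big)^2,\qquad\omega=c\,r^{-3}.\tag{4.3}$$
It is essential that this constant does not depend on $R$.

### 4.2 Gaussian smoothing

Introduce variables $\eta_\alpha$ as follows. There is one for each site and each boson or fermion component, with weight $\omega_\alpha=e\omega$. There are also the two variables $\sigma_0,\sigma_x$, with weight $\omega_\alpha=1/\mathfrak s$. Each variable is located in a block $B_\alpha$. For a power series $F$ in these variables, define
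$$\|F\|=\sup_{p\ge0}\ \sup_{\alpha_1,\dots,\alpha_p}\frac{|\partial_{\alpha_1}\cdots\partial_{\alpha_p}F(0)|}{\prod_i\omega_{\alpha_i}\prod_B\sqrt{p_B!}},$$
where $p_B$ is the number of $\alpha_i$ located in $B$. The notation $F(P\eta)$ means that $P$ is applied to each field component, with $\sigma_0,\sigma_x$ unchanged.

**Lemma 4.1.** *Let $j_0$ be sufficiently large, independently of $R$. If $|F|_{\varphi,\mathfrak s}\le\mathcal R(X,\varphi)$ for all $\varphi$, then $\|(\mathbb E_\Gamma\theta F)(P\eta)\|\le2^{|X|}$.*

*Proof.* By treating the four $\sigma$-components separately, we may assume that $F$ does not depend on $\sigma$.

*The regulator.* Multiply $\varphi$ by a smooth cutoff at scale $r$ which equals 1 on $B^\square$. Write each difference of the product as a sum of its fourth mixed differences over an orthant, and apply the Cauchy–Schwarz inequality. This gives $\log\mathcal R(X,\varphi)\le(\varphi,\mathsf Q\varphi)$, where
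$$(\varphi,\mathsf Q\varphi)=c\,r^{-2}\sum_{|\alpha|\le p_\Phi+4}r^{2|\alpha|}\sum_{y:\,\mathrm{dist}(y,X)\le cr}|\nabla^\alpha\varphi_y|^2 .$$
By (3.2) and (4.2), $\Gamma^{1/2}\mathsf Q\Gamma^{1/2}$ has operator norm $O(\mu^{-4})$ and trace $O(\mu^{-4}|X|)$. Thus, for large $j_0$,
$$\mathbb E_\Gamma\,\mathcal R(X,\cdot)^2\le\det(1-4\Gamma^{1/2}\mathsf Q\Gamma^{1/2})^{-1/2}\le4^{|X|}.\tag{4.4}$$

*Fermions.* Let $n=0$ and fix the boson field. We integrate the fermions, differentiate in directions $f_1,\dots,f_a$ for $\psi$ and $\bar f_1,\dots,\bar f_b$ for $\bar\psi$, and then set the fermions to zero. Each direction is of the form $P\delta_u$.

On the monomial $\psi_{u_1}\cdots\psi_{u_p}\bar\psi_{v_1}\cdots\bar\psi_{v_q}$, the result is zero unless $p-a=q-b$. In that case it equals, up to a sign depending only on the degrees,
$$\det\begin{pmatrix}\Gamma_{u_i-v_l}&f_l(u_i)\\ \bar f_i(v_l)&0\end{pmatrix}.$$
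Let $e_u=\Gamma^{1/2}\delta_u$. The entries of this matrix are the inner products of the vectors $(e_{u_i},e_{u_i},0)$ and $(0,0,\Gamma^{-1/2}\bar f_i)$ with the vectors $(e_{v_l},0,e_{v_l})$ and $(0,\Gamma^{-1/2}f_l,0)$.

Finite differences in an argument $u$ replace $e_u$ by $\nabla^\alpha e_u$. By (3.2) and (4.2), $\sqrt2\,\|\nabla^\alpha e_u\|_2\le\ell r^{-|\alpha|}$ for $|\alpha|\le p_\Phi$, if $j_0$ is large. By Gram's inequality and (4.3), the determinants divided by $\omega^{a+b}$ therefore form an admissible array in the definition of $|F|_\varphi$.

So the operation turns $F$ into a function $\Psi$ of the boson field with $|\Psi|\le\omega^{a+b}\mathcal R(X,\cdot)$. For $n\ge1$ we simply take $\Psi=F$ and $a=b=0$.

*Bosons.* Let $\zeta$ be Gaussian with covariance $\Gamma$. By the Cameron–Martin formula,
$$\mathbb E\,\Psi(\zeta+P\eta)=\mathbb E\Big[\Psi(\zeta)\,e^{(\zeta,\Gamma^{-1}P\eta)-\frac12(P\eta,\Gamma^{-1}P\eta)}\Big].$$
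The right-hand side is entire in $\eta$. By the Cauchy–Schwarz inequality and (4.4), it is bounded by $2^{|X|}\omega^{a+b}e^{|P\eta|_\Gamma^2/2}$.

Given boson labels $\alpha_1,\dots,\alpha_p$, take $\eta=\sum_iz_i\delta_{\alpha_i}$ with $|z_i|=\omega^{-1}p_{B_{\alpha_i}}^{-1/2}$. Then $|P\eta|^2_\Gamma\le p$ by (4.3). Cauchy's estimate bounds the derivative by
$$2^{|X|}\omega^{a+b+p}e^{p/2}\prod_Bp_B^{p_B/2}\le2^{|X|}(e\omega)^{a+b+p}\prod_B\sqrt{p_B!}.\qquad∎$$

We now fix $j_0$, so that $r\asymp m^{-1}$.

### 4.3 Polymer representation

Define
$$\mathcal Z(\eta)=\mathcal N^{-1}(\mathbb E_E\theta Z_0)(P\eta),\qquad\mathcal Z^{\rm free}(\eta)=\big(\mathbb E_\Gamma\theta(O_0O_x)\big)(P\eta).$$

**Lemma 4.2.** *Given $R$ and $\epsilon>0$, there are constants $\mathfrak s_0,c_\epsilon>0$ such that the following holds for $\mathfrak s=\mathfrak s_0/\ell$ and small $m$. We have*
$$\mathcal Z=\sum_{\{U_i\}}\prod_iF(U_i),\tag{4.5}$$
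*summed over collections of pairwise disjoint connected polymers, where $F(U)$ is even in the fermions and depends only on variables in $U$. The same holds for $\mathcal Z^{\rm free}$ with activities $F^{\rm free}$, and*
$$\|F^{\rm free}(U)\|\le\epsilon^{|U|},\qquad\|F(U)-F^{\rm free}(U)\|\le c_\epsilon\gamma\,\epsilon^{|U|}.$$

*Proof.* Let $I^{\rm free}(B)=\prod_{y\in\{0,x\}\cap B}O_y$. Given $\epsilon'\in(0,\frac16)$, choose $\mathfrak s_0\le1$ so that $|I^{\rm free}(B)-1|_{\varphi,\mathfrak s}\le\epsilon'\mathcal R(B,\varphi)$.

The polynomial $V(B)$ has seminorm $O(\gamma)(1+\|\varphi\|_B)^4$. Since $(\psi_y\bar\psi_y)^2=0$, it is the sum of the nonnegative scalar $\frac14g_j\sum_{y\in B}|\varphi_y|^4$ and a term of seminorm $O(\gamma)(1+\|\varphi\|_B)^2$. Hence
$$|e^{-V(B)}-1|_\varphi\lesssim\gamma(1+\|\varphi\|_B)^4e^{O(\gamma)\|\varphi\|_B^2}.$$
With Theorem 3.1, this gives $|I(B)-I^{\rm free}(B)|_{\varphi,\mathfrak s}\lesssim\gamma\,\mathcal R(B,\varphi)$.

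Writing $I=1+(I-1)$, we obtain $\mathcal N^{-1}\mathbb E_w\theta Z_0=\sum_XJ(X)$, where
$$J(X)=\sum_{Y\subset X}K(Y)\prod_{B\subset X\setminus Y}(I(B)-1).$$
Similarly, $O_0O_x=\sum_XJ^{\rm free}(X)$ with $J^{\rm free}(X)=\prod_{B\subset X}(I^{\rm free}(B)-1)$. Both $J$ and $J^{\rm free}$ factorise over connected components.

Insert $I-1=(I^{\rm free}-1)+(I-I^{\rm free})$ into $J$. Then $J(X)-J^{\rm free}(X)$ is a sum of at most $3^{|X|}$ products. Each contains at least one factor $I-I^{\rm free}$ or one component of $K$. For small $m$, any such factor on a polymer $Y$ is bounded by $c_{\epsilon'}\gamma\,\epsilon'^{|Y|}\mathcal R(Y,\varphi)$, and $c_{\epsilon'}\gamma\le1$. Therefore
$$|J^{\rm free}(X)|_{\varphi,\mathfrak s}\le\epsilon'^{|X|}\mathcal R(X,\varphi),\qquad|J(X)-J^{\rm free}(X)|_{\varphi,\mathfrak s}\le c_{\epsilon'}\gamma\,(3\epsilon')^{|X|}\mathcal R(X,\varphi).$$

Let $X^+$ be the union of the blocks within distance $(2R+62)r$ of $X$. Call blocks $B,B'$ linked if $B^+\cap B'^+\ne\varnothing$, and decompose $X$ into its linked components $X_i$. The sets $X_i^+$ are connected and disjoint. The sets $X_i^\square$ are separated by more than the range of $\Gamma$, so $\mathbb E_\Gamma\theta$ factorises over them. Since $\mathbb E_E\theta=\mathbb E_\Gamma\theta\circ\mathbb E_w\theta$, we obtain (4.5) with
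$$F(U)=\sum_{X\text{ linked}:\,X^+=U}\big(\mathbb E_\Gamma\theta J(X)\big)(P\eta).$$
We define $F^{\rm free}$ in the same way.

The sum has at most $2^{|U|}$ terms, each with $|X|\ge|U|/|B^+|$. By Lemma 4.1, it suffices to choose $\epsilon'$ so that $2(6\epsilon')^{1/|B^+|}\le\epsilon$. ∎

## 5 Proof of Proposition 2.1

In Sections 5.1 and 5.2, $\mathcal Z$ is any series of the form (4.5), and
$$\mathcal L=\tfrac12\sum_{\alpha,\alpha'}D_{\alpha\alpha'}\partial_\alpha\partial_{\alpha'}$$
is any operator which pairs commuting variables with commuting ones and anticommuting variables with anticommuting ones. The matrix $D$ is symmetric on the former and antisymmetric on the latter. Let $|B-B'|$ be the torus distance between block centres, in units of $r$, and set
$$d_{BB'}=\sum_{\alpha:B_\alpha=B}\ \sum_{\alpha':B_{\alpha'}=B'}\omega_\alpha\omega_{\alpha'}|D_{\alpha\alpha'}|.$$
Let $H$ be the Hessian at zero of $\log(e^{\mathcal L}\mathcal Z)$ in the commuting variables. With $D$ restricted to those variables, the one-particle irreducible kernel is
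$$\Pi=H(1+DH)^{-1}=(1+HD)^{-1}H .$$

### 5.1 Cluster expansion

We use the theorem of Kotecký and Preiss [18] in the following form. Let $\Xi=\sum\prod_i\mathsf w(Y_i)$, summed over collections of disjoint nonempty sets of blocks. Suppose that $t(Y)\ge0$ and that, for every $B$,
$$\sum_{Y\ni B}|\mathsf w(Y)|e^{|Y|+t(Y)}\le1.\tag{5.1}$$
Then $\Xi\ne0$ and $\log\Xi=\sum_{\mathcal C}\phi^T(\mathcal C)$. The sum is over families $\mathcal C$ which are connected under intersection, and $\phi^T(\mathcal C)$ depends analytically on the activities in $\mathcal C$ alone. Moreover, the sum of $|\phi^T(\mathcal C)|\exp\sum_{Y\in\mathcal C}t(Y)$ over families covering a given block is at most 1.

**Lemma 5.1.** *There are absolute constants $\epsilon_1,\delta_1>0$ with the following property. Suppose that $\|F(U)\|\le\epsilon_1^{|U|}$ and $d_{BB'}\le\delta_1e^{-|B-B'|/10}$. Then the series for the Taylor coefficients of $e^{\mathcal L}\mathcal Z$ converge absolutely, the constant term is nonzero, $1+DH$ is invertible, and*
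$$|\Pi_{\alpha\alpha'}|\le2\,\omega_\alpha\omega_{\alpha'}.$$
*If $F$ and $D$ depend holomorphically on parameters within these bounds, then so does $\Pi$.*

*Proof.* Rescale the variables so that all $\omega_\alpha=1$. Write $\mathcal L=\sum_b\mathcal L_b$, summed over unordered pairs $b=\{B,B'\}$ including $B=B'$, and let $|b|=|B-B'|$. Then
$$e^{\mathcal L}=\sum_{\mathbf k}\prod_b\frac{\mathcal L_b^{k_b}}{k_b!}.$$
The term $\mathbf k$ places $p_B=\sum_{B'\ne B}k_{BB'}+2k_{BB}$ derivatives in $B$.

Let $q_b=c_0e^{-|b|/40}$, with an absolute constant $c_0$ such that $2\sum_{b\ni B}q_b\le1$. By the multinomial theorem, $p_B!\le\prod_{b\ni B}k_b!\,q_b^{-k_b}$, where the factor for $b=\{B,B\}$ is taken twice. Consequently
$$\prod_B\sqrt{p_B!}\le\prod_bk_b!\,q_b^{-k_b}.\tag{5.2}$$
Together with $(p+p')!\le2^{p+p'}p!\,p'!$, this bounds the series for each Taylor coefficient by a product of geometric series with ratios $2d_b/q_b$. These converge if $\delta_1$ is small, uniformly in any parameters.

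Fix commuting variables $\alpha,\alpha'$ and complex numbers $|z|,|z'|\le1$. Apply $(1+z\partial_\alpha)(1+z'\partial_{\alpha'})$ to every $F(U)$. Since the polymers in (4.5) are disjoint, this applies the same operator to $\mathcal Z$. Let $\Xi(z,z')$ be the constant term after applying $e^{\mathcal L}$. Then $H_{\alpha\alpha'}=\partial_z\partial_{z'}\log\Xi(0,0)$.

A derivative of order $p$ of a modified activity is bounded by $(12\epsilon_1)^{|U|}2^{p/2}\prod_B\sqrt{p_B!}$. By (5.2), the contribution of $(\{U_i\},\mathbf k)$ to $\Xi$ is therefore at most
$$\prod_i(12\epsilon_1)^{|U_i|}\prod_b(2d_b/q_b)^{k_b}.$$
It vanishes unless every bond with $k_b>0$ has both ends in $\bigcup_iU_i$, and it factorises over the groups of polymers connected by such bonds. Summing the connected configurations with union $Y$ defines activities $\mathsf w(Y)$ for $\Xi$.

Let $v_b=2d_be^{|b|/40}/q_b$, and choose $\delta_1$ so that $\sum_{b\ni B}v_b\le\frac12$. We estimate $\mathsf w(Y)$ using three observations.

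- Each connected configuration contains a spanning tree $\mathcal T$ of $Y$ whose edges either join adjacent blocks or have $k_b\ge1$. In particular, $\operatorname{diam}Y\le2|Y|+\sum_bk_b|b|$.
- A partition of $Y$ into connected polymers is determined by which adjacent pairs lie in the same part. There are at most $2^{40|Y|}$ such partitions.
- We have $\prod_{b\subset Y}(1-v_b)^{-1}\le e^{|Y|}$.

It follows that, with an absolute constant $c$,
$$|\mathsf w(Y)|\,e^{|Y|+\operatorname{diam}Y/40}\le(c\epsilon_1)^{|Y|}\sum_{\mathcal T}\prod_{b\in\mathcal T}\big(1_{b\text{ adjacent}}+v_b\big).$$
A block has 80 neighbours. By Cayley's formula, the sum over $Y\ni B$ is at most
$$\sum_{l\ge1}\frac{l^{l-2}}{(l-1)!}\,81^{l-1}(c\epsilon_1)^l .$$
This is at most 1 for small $\epsilon_1$, so (5.1) holds with $t(Y)=\operatorname{diam}Y/40$.

Only families covering both $B_\alpha$ and $B_{\alpha'}$ contribute to $\partial_z\partial_{z'}\log\Xi$. Cauchy's formula therefore gives $|H_{\alpha\alpha'}|\le e^{-|B_\alpha-B_{\alpha'}|/40}$. Decreasing $\delta_1$ if necessary, $HD$ has norm at most $\frac12$ on $\ell^\infty$. The remaining assertions follow from the Neumann series. ∎

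### 5.2 Decay of the irreducible kernel

The next lemma adapts Spencer's argument [24]. We use spherical walls in order to obtain the Euclidean distance.

**Lemma 5.2.** *Let $\beta>0$. Suppose that*
$$\|F(U)\|\le(e^{-4\beta}\epsilon_1)^{|U|},\qquad d_{BB'}\le\delta_1e^{-\beta}e^{-(\beta+1/10)|B-B'|}.$$
*Then $|\Pi_{\alpha\alpha'}|\le2\,\omega_\alpha\omega_{\alpha'}\,e^{-2\beta(|B_\alpha-B_{\alpha'}|-1)}$.*

*Proof.* For each integer $1\le l\le|B_\alpha-B_{\alpha'}|$, wall $l$ separates the blocks with $|B-B_\alpha|<l$, called side $-$, from the others, called side $+$. Associate to it a parameter $s_l\in\mathbb C$ with $|s_l|\le e^\beta$. Multiply each entry of $D$ by $s_l$ for each wall separating its two variables. Multiply $F(U)$ by $s_l^2$ for each wall which has blocks of $U$ on both sides.

At most $|B-B'|+1$ walls separate $B$ from $B'$, and at most $2|U|$ walls cut a connected polymer $U$. Thus Lemma 5.1 applies, and $\Pi_{\alpha\alpha'}(s)$ is holomorphic on the polydisc and bounded by $2\omega_\alpha\omega_{\alpha'}$.

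Fix $l$ and the other parameters. Let a dot denote $\partial_{s_l}$ at $s_l=0$. We have
$$\mathcal Z=\mathcal Z^-\mathcal Z^++O(s_l^2),\qquad\mathcal L=\mathcal L^-+\mathcal L^++s_l\dot{\mathcal L},$$
where $\dot{\mathcal L}$ has one derivative on each side. With $f^\pm=\log(e^{\mathcal L^\pm}\mathcal Z^\pm)$, it follows that
$$\log(e^{\mathcal L}\mathcal Z)=f^-+f^++s_l\sum_{u\in-,\,v\in+}\dot D_{uv}\,\partial_uf^-\,\partial_vf^++O(s_l^2).$$
Terms with anticommuting $u,v$ vanish when the fermions are set to zero.

Hence $H$ is block diagonal at $s_l=0$, and $\dot H^{-+}=H^{--}\dot D^{-+}H^{++}$. Differentiation of the definition of $\Pi$ gives
$$\dot\Pi=(1+HD)^{-1}\big(\dot H-H\dot DH\big)(1+DH)^{-1}.$$
The outer factors are block diagonal, and the $-+$ block of the middle factor is zero. So $\Pi_{\alpha\alpha'}=O(s_l^2)$.

This holds for every $l$, so $\Pi_{\alpha\alpha'}(s)/\prod_ls_l^2$ is holomorphic. The maximum principle bounds its value at $s=(1,\dots,1)$ as claimed. ∎

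### 5.3 Completion of the proof

*The irreducible kernels.* Let $\mathcal L=\mathcal L_D$, with the kernel $D$ of Section 4.1 acting on each field component and not on $\sigma_0,\sigma_x$. Take $\beta=\frac45\mu$. By (4.1) and (4.3),
$$d_{BB'}\le c\,e^{-R/20}e^{-0.9\mu|B-B'|},$$
with $c$ independent of $R$. Since $1\le\mu\le L^{j_0}$, we can fix $R$ so that the hypothesis on $d_{BB'}$ in Lemma 5.2 holds. We then apply Lemma 4.2 with $2\epsilon=e^{-4L^{j_0}}\epsilon_1$.

Lemma 5.2 applies to the activities $F^{\rm free}+t(F-F^{\rm free})$ for all complex $|t|\le1/(c_\epsilon\gamma)$. The Schwarz lemma in $t$ gives
$$|\Pi_{\alpha\alpha'}-\Pi^{\rm free}_{\alpha\alpha'}|\lesssim\gamma\,\omega_\alpha\omega_{\alpha'}\,e^{-\frac85\mu|B_\alpha-B_{\alpha'}|}.\tag{5.3}$$

To identify these kernels, we first note that
$$e^{\mathcal L}\mathcal Z=\mathcal N^{-1}(\mathbb E_C\theta Z_0)(P\eta).\tag{5.4}$$
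Indeed, $\mathcal L_D$ in the variable $\eta$ corresponds to $\mathcal L_{PDP}$ in the original fields, and $C=E+PDP$. The fermionic series is finite. The coefficients of $Z_0$ are Schwartz functions of $\varphi$. After Fourier transformation in $\varphi$, the bosonic series converges by dominated convergence, because $|(v,PDPv)|\le(v,Ev)$.

With the external fermion field set to zero, a change of variables gives
$$(\mathbb E_C\theta Z_0)(\varphi)=e^{-\frac12(\varphi,M\varphi)}\,\mathbb E_C\big[Z_0(\zeta)e^{(\zeta,M\varphi)}\big].$$
Write $\tilde G$ for the normalised two-point function on $\Lambda$, and set $\mathsf H=P^2(M^2\tilde G-M)$ and $\mathsf b=\tilde GMP$. Then (5.4) gives
$$H_{(u,i),(v,i')}=\delta_{ii'}\mathsf H_{u-v},\qquad H_{\sigma_y,(u,i)}=h_y^i\,\mathsf b_{y-u},\qquad H_{\sigma_0\sigma_x}=\tilde G_x .$$
The corresponding entries of $\Pi$ have the same form, with $\mathsf H,\mathsf b,\tilde G$ replaced by
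$$\Sigma=\frac{\mathsf H}{1+D\mathsf H},\qquad\mathsf a=\frac{\mathsf b}{1+D\mathsf H},\qquad\pi=\tilde G-\frac{\mathsf b^2D}{1+D\mathsf H}.$$
These kernels are real and even, and do not depend on the choice of $x$. They satisfy
$$\tilde G=\pi+\mathsf a^2D(1-\Sigma D)^{-1}.\tag{5.5}$$

For $\mathcal Z^{\rm free}$, the three Hessian kernels are $0,P,C_>$, so the three irreducible kernels are $0,P,\Gamma$. The weights are of order $m^3$ for field variables and of order $m$ for $\sigma_0,\sigma_x$. Thus (5.3) reads
$$|\Sigma_y|\lesssim\gamma m^6e^{-\frac85m|y|},\qquad|\mathsf a_y-P_y|\lesssim\gamma m^4e^{-\frac85m|y|},\qquad|\pi_x-\Gamma_x|\lesssim\gamma m^2e^{-\frac85m|x|}.\tag{5.6}$$
The first two bounds hold for all $y$, and the third for $|x|\ge Lr$.

*Infinite volume.* By (5.6), along a subsequence of $N$ the kernels $\Sigma$ and $\mathsf a$ converge in $\ell^1(\mathbb Z^4)$. The limits are real and even and obey the same bounds. Since $\|\Sigma D\|_1\lesssim\gamma$, we may pass to the limit in the last term of (5.5).

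On $\mathbb Z^4$, define
$$S=\Sigma Q,\qquad A=(\mathsf a^2-P^2)Q-ES .$$
Using $Q=MD$ and $ME=1-P^2Q$, we find
$$E+\frac{\mathsf a^2D}{1-\Sigma D}=E+\frac{\mathsf a^2Q}{M-S}=\frac{1+A}{M-S}=\mathsf U .$$
Take $R_1=(2R+2+L)L^{j_0}$. If $m|x|\ge R_1$, then $|x|\ge Lr$, and $E_x=\Gamma_x=0$ by (4.2). So (5.5) and (5.6) give the required bound on $\tilde G_x-\mathsf U_x$.

It remains to verify (2.2). Let $\|\cdot\|_*$ be the $\ell^1$ norm with weight $e^{\frac32m|y|}$, which is submultiplicative under convolution. By (5.6),
$$\|\Sigma\|_*\lesssim\gamma m^2,\qquad\|\mathsf a-P\|_*\lesssim\gamma.$$
Since $P,E,Q$ have range $O(m^{-1})$, the bounds of Section 4.1 give
$$\|P\|_*\lesssim1,\qquad\|E\|_*\lesssim m^{-2},\qquad\|\nabla^\alpha Q\|_*\le c_\alpha m^{|\alpha|}.$$
Placing all differences on $Q$ in the definitions of $S$ and $A$ proves (2.2). ∎

## A Asymptotics of the perturbed Green function

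*Proof of Proposition 2.2.* For $z=p+i\kappa$, where now $p,\kappa\in\mathbb R^4$, let
$$\mathsf F(z)=m^{-2}(\hat M-\hat S)(mz),\qquad\mathsf A(z)=\hat A(mz).$$
We consider $|\kappa|\le\frac54$ and $|p|_\infty\le4/m$. By (2.2), each derivative of $\mathsf A(z)$ and of $m^{-2}\hat S(mz)$ is $O(\gamma(1+|p|)^{-l})$ for every $l$. Expanding the cosines in $\hat M$, we obtain
$$\big|\partial^\alpha\big(\mathsf F(z)-1-z\cdot z\big)\big|\le c_\alpha\,\delta(p)(1+|p|)^{2-|\alpha|},\qquad\delta(p)=\gamma+m^2|p|^2.\tag{A.1}$$
Since $S$ is real,
$$\begin{aligned}\operatorname{Re}\mathsf F(p+i\kappa)-\mathsf F(i\kappa)&=\frac2{m^2}\sum_{l=1}^4\cosh(m\kappa_l)(1-\cos mp_l)\\&\quad+\frac1{m^2}\sum_uS_ue^{m\kappa\cdot u}\big(1-\cos(mp\cdot u)\big)\gtrsim|p|^2,\end{aligned}\tag{A.2}$$
because the second sum is $O(\gamma|p|^2)$.

*The norm.* The function $\kappa\mapsto\mathsf F(i\kappa)$ is real and even, and is within $O(\gamma)$ of $1-|\kappa|^2$ in $C^2$. Hence
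$$\Omega=\{\kappa:|\kappa|\le\tfrac54,\ \mathsf F(i\kappa)\ge0\}$$
is a symmetric convex body lying between the balls of radii $1\pm O(\gamma)$. We define $|x|_\varepsilon=\max_{\kappa\in\Omega}\kappa\cdot x$.

Fix $x$, write $y=mx$ and $s=|y|\ge1$, and let $\kappa$ be the maximiser. Then $\mathsf F(i\kappa)=0$, and the gradient of $\mathsf F(i\,\cdot)$ at $\kappa$ is a negative multiple of $y$. By (A.1), $\kappa=y/s+O(\gamma)$.

By (A.2), we may shift the contour in the definition of $\mathsf U_x$ by $itm\kappa$ for any $t<1$. We then let $t\uparrow1$, which is justified because $|p|^{-2}$ is locally integrable. Let $\vartheta_1$ be smooth, supported in $(-4,4)^4$, equal to 1 near the origin, and such that its $2\pi\mathbb Z^4$-translates sum to 1. Then
$$m^{-2}e^{\kappa\cdot y}\,\mathsf U_x=\int_{\mathbb R^4}\vartheta_1(mp)\,\frac{1+\mathsf A(p+i\kappa)}{\mathsf F(p+i\kappa)}\,e^{ip\cdot y}\frac{dp}{(2\pi)^4}.\tag{A.3}$$

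*Comparison with the continuum.* Choose orthonormal coordinates in which $y=se_1$. Let
$$\mathsf F_0(p)=|p|^2+2ip_1,\qquad\rho=|\mathsf F_0|\asymp|p_1|+|p|^2,\qquad\tilde\rho=\frac\rho{1+|p|}.$$
As a tempered distribution, $1/\mathsf F_0$ is the Fourier transform of $y\mapsto e^{y_1}\mathcal G(|y|)$.

The difference $f(p)=\mathsf F(p+i\kappa)-\mathsf F_0(p)$ obeys the bounds in (A.1). By the choice of $\kappa$, it also satisfies $f(0)=0$ and $\partial_lf(0)=0$ for $l=2,3,4$. Therefore, on the support of $\vartheta_1(mp)$ and for $0\le l\le5$,
$$|\partial_1^lf|\lesssim\delta(p)\,\rho\,\tilde\rho^{-l},\qquad|\partial_1^l\mathsf F_0|\lesssim\rho\,\tilde\rho^{-l},\qquad|\mathsf F(p+i\kappa)|\gtrsim\rho .$$
The last bound follows from the first when $|p|\le1$, and from (A.2) when $|p|\ge1$.

The symbol in (A.3) differs from $1/\mathsf F_0$ by
$$\Psi=\frac{\vartheta_1\mathsf A}{\mathsf F}-\frac{\vartheta_1f}{\mathsf F\,\mathsf F_0}-\frac{1-\vartheta_1}{\mathsf F_0}.$$
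Since $\delta(p)\gtrsim1$ wherever $\vartheta_1(mp)\ne1$, the product rule gives
$$|\partial_1^l\Psi|\lesssim\delta(p)\,\rho^{-1}\tilde\rho^{-l}\qquad(0\le l\le5).$$

Let $\vartheta_2$ be smooth, supported in the unit ball, and equal to 1 near the origin. Split $\Psi$ using the cutoff $\vartheta_2(sp_1,\sqrt s\,p_2,\sqrt s\,p_3,\sqrt s\,p_4)$. The set $\{\rho\le t\}$ has volume $O(t^{5/2})$, so the inner part has integral $O(\gamma s^{-3/2})$.

On the outer part, integrate by parts five times in $p_1$. A derivative of the cutoff costs a factor $s$, which is $O(1/\tilde\rho)$ on its support. The inverse Fourier transform of the outer part at $y$ is thus bounded by a multiple of
$$\gamma s^{-5}\int_{|p|\le1,\ \rho\gtrsim1/s}\rho^{-6}\,dp+s^{-5}\int_{|p|\ge1}(\gamma+m^2|p|^2)|p|^{-7}dp\lesssim\gamma s^{-3/2}.$$
We conclude that
$$m^{-2}e^{m|x|_\varepsilon}\,\mathsf U_x=e^s\mathcal G(s)+O(\gamma s^{-3/2}).$$

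For $s\ge\frac12$, the function $e^s\mathcal G(s)$ is of order $s^{-3/2}$ and has logarithmic derivative $O(1/s)$. Since $m|x|_\varepsilon=s(1+O(\gamma))$, the right-hand side equals $e^{m|x|_\varepsilon}\mathcal G(m|x|_\varepsilon)(1+O(\gamma))$. ∎
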